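\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate]{leftmargin=2.2em,itemsep=3pt}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\boldsymbol 1}
\newcommand{\hH}{\widehat H}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Tv}{Tv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tp}{top}

\title{Sierksma's conjecture fails for four parts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sierksma conjectured in 1979 that every set of $(d+1)(r-1)+1$ points in $\R^d$ has at least $(r-1)!^d$ Tverberg partitions into $r$ parts. We show that for $r=4$ this is false by a factor exponential in $d$. The same holds for every $r\ge4$ that is not a power of a prime $p\ge5$. The cases $r=4,8,9,16,27,\ldots$ also refute the topological version of the conjecture, which concerns continuous maps and prime powers~$r$.
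\end{abstract}

\section{Introduction}\label{sec:intro}

Fix an integer $r\ge3$, and put $m=r-1$. A \emph{Tverberg partition} of a finite family of points in $\R^d$ is an unordered partition into $r$ parts whose convex hulls have a common point. Tverberg~\cite{Tverberg} proved that every family of $(d+1)m+1$ points has one. Let $\Tv_r(d)$ be the smallest number of Tverberg partitions of such a family.

Placing $m$ points near each vertex of a $d$-simplex and one point at its center shows that $\Tv_r(d)\le m!^d$. Sierksma~\cite{Sierksma} conjectured that
\[
 \Tv_r(d)=m!^d .
\]
This is known as the Dutch cheese problem; see~\cite[\S4.1]{BS} and~\cite[\S4.1]{BK}. When $r$ is a prime power, Tverberg's theorem extends to continuous maps from the $(d+1)m$-dimensional simplex to $\R^d$~\cite{Ozaydin,Volovikov}. The \emph{topological version} of the conjecture asks for the same count in that setting~\cite{SZ,BS}.

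\subsubsection*{Previous work}

Vu\v{c}i\'c and \v{Z}ivaljevi\'c~\cite{VZ} proved, for prime $r$, a lower bound that is roughly the square root of the conjectured one, and Hell~\cite{Hell07} extended it to prime powers. Both bounds hold for continuous maps. Blagojevi\'c and Blagojevi\'c~\cite{BB} recently obtained comparable affine bounds for every $r$. The conjecture is true for $d=1$, and Hell~\cite{Hell08} confirmed it for $(r,d)=(3,2)$; see also Sober\'on~\cite{Soberon}. White~\cite{White} and Bukh, Loh, and Nivasch~\cite{BLN} found many further configurations with exactly $m!^d$ partitions.

Our starting point is Norin's recent solution~\cite{Norin} of a related counting problem. He proved that the optimal constant in the first selection lemma in $\R^d$ is $\theta_d=(d+1)!/(d+1)^{d+1}$, for affine and continuous maps alike. The same constant governs Sierksma's problem. Indeed, the conjecture says precisely that a uniformly random coloring of the points with $r$ colors is a Tverberg partition with probability at least $\theta_{r-1}^{\,d+1}$, that is, one factor $\theta_{r-1}$ for each homogeneous coordinate.

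\subsubsection*{Our results}

We show that these factors do not multiply, even when $r$ is a prime power.

\begin{theorem}\label{thm:main}
Let $r\ge4$, and suppose that $r$ is not of the form $p^a$ with $a\ge1$ and $p\ge5$ prime. Then there is $c>0$ such that
\[
 \Tv_r(d)\le(1-c)^d\,(r-1)!^d
\]
for all sufficiently large $d$.
\end{theorem}

The examples can be taken in general position. The main cases are $r=2^a$ and $r=3^a$ with $a\ge2$. Since affine maps are continuous, the topological version fails for these $r$ as well. We do not settle the remaining values of $r$, and the dimensions we need are very large.

Theorem~\ref{thm:main} follows from two statements about equivariant maps. Let $V=\R^r/\R(1,\ldots,1)$, and let $w_1,\ldots,w_r\in V$ be the images of the unit vectors. For $d\ge1$ and $n=(d+1)m+1$, the \emph{deleted product} $X_d$ consists of the nonnegative $n\times r$ matrices in which each row has at most one nonzero entry and each column has sum one. It is a polyhedron of dimension $dm$. The symmetric group $S_r$ acts on $V$ and permutes the columns of $x\in X_d$. A zero $x$ of a piecewise linear (PL) map $G:X_d\to V^d$ is \emph{simple} if no row of $x$ vanishes and $G$ is affine and injective near $x$.

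Put $\xi_i(x)=\sum_jx_{ij}w_j$. For generic points $p_1,\ldots,p_n\in\R^d$, the zeros of the linear map $\sum_ip_i\otimes\xi_i$ are simple and correspond to the ordered Tverberg partitions. The next theorem shows that, once the dimension is allowed to grow, nonlinear maps do no better.

\begin{theorem}\label{thm:affine}
Let $r\ge3$, and let $G:X_d\to V^d$ be an $S_r$-equivariant PL map with $t$ zeros, all simple. Then
\[
 \inf_{d'}\frac{\Tv_r(d')}{m!^{d'}}\le\frac{t}{r!\,m!^d}.
\]
\end{theorem}

\begin{theorem}\label{thm:map}
For $r$ as in Theorem~\ref{thm:main}, there are $d\ge1$ and an $S_r$-equivariant PL map $X_d\to V^d$ with fewer than $r!\,m!^d$ zeros, all simple.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorems~\ref{thm:affine} and~\ref{thm:map}]
Put $\varrho(d)=\Tv_r(d)/m!^d$, so that $\varrho\le1$. The two theorems give $\varrho(d_0)<1$ for some $d_0$. By Lemma~\ref{lem:glue} below, $\varrho(d+d_0+1)\le\varrho(d_0)\varrho(d)$ for every $d\ge0$. Hence $\varrho(d)$ decays exponentially.
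\end{proof}

\subsubsection*{Proof outline}

The zeros of an equivariant map are recorded by a tensor. For Sierksma's configuration this is $D^{\otimes k}$, where $D$ is the $m\times m$ determinant, and its $m!^k$ monomials correspond to the Tverberg partitions. Changing the map changes the tensor by a sum over the group $S_r$. To prove Theorem~\ref{thm:map} we find such a change that reduces the number of monomials.

For $r=p^a$ it suffices to work with the elementary abelian group $E$ of order $r$. The key step is Lemma~\ref{lem:cycle}. Each factor $D$ can be expanded in monomials avoiding any one color. We arrange the factors in a cycle and let each factor choose the color avoided by the next. Up to a negligible error, this gives an expansion of $D^{\otimes k}$ that has the usual number of monomials and is invariant under a subgroup of index $p$. The extra symmetry lets us divide the cohomology class of $D^{\otimes k}$ by the class of a character of $E$, with a saving in the number of monomials. Dividing by all nontrivial characters removes exactly two factors $D$. For $p\le3$ and $a\ge2$, the total saving exceeds $m!^2$.

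To prove Theorem~\ref{thm:affine} we construct a gadget of $3m$ vectors in $\R^3$. For every generic input it has exactly $m!^3$ admissible colorings, which is Sierksma's count, but its average output is a nonlinear function of the input. Every equivariant PL map is computed by a circuit whose gates apply this function. We replace each gate by many copies of the gadget. By concentration, almost all colorings then simulate the circuit, and these yield Tverberg partitions only near the zeros of $G$.

\subsubsection*{Organization}

Section~\ref{sec:prelim} sets up the tensors and their cohomology classes. Section~\ref{sec:short} constructs the short tensor, and Section~\ref{sec:maps} deduces Theorem~\ref{thm:map}. Section~\ref{sec:affine}, which is independent of Sections~\ref{sec:short} and~\ref{sec:maps}, proves Theorem~\ref{thm:affine}.

\section{Preliminaries}\label{sec:prelim}

\subsubsection*{Colorings}

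We use Sarkaria's reformulation~\cite{Sarkaria}. A family of vectors $a_i\in\R^{d+1}$ is \emph{pointed} if some linear functional is positive on all of them. A coloring $i\mapsto j(i)\in\{1,\ldots,r\}$ is \emph{Tverberg} if
\begin{equation}\label{eq:tverberg}
 \sum_i\lambda_i\,a_i\otimes w_{j(i)}=0
\end{equation}
for some $\lambda_i\ge0$, not all zero. The equation says that $\sum_{j(i)=j}\lambda_ia_i$ does not depend on $j$. A pointed family can be rescaled into an affine hyperplane, and its Tverberg colorings then become the ordered Tverberg partitions of a family of points in $\R^d$.

A small perturbation creates no new Tverberg partition, so $\Tv_r(d)$ is attained by a generic family. For a generic family of $(d+1)m+1$ points, a dimension count shows that every nonzero nonnegative solution of~\eqref{eq:tverberg} is strictly positive; see~\cite[\S1]{BB}.

\begin{lemma}\label{lem:glue}
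For $d,d'\ge0$ we have $\Tv_r(d+d'+1)\le m!\,\Tv_r(d)\Tv_r(d')$.
\end{lemma}
\begin{proof}
Take generic extremal pointed families $a_0,a_1,\ldots\in\R^{d+1}$ and $a'_0,a'_1,\ldots\in\R^{d'+1}$. The vectors $(a_0,a'_0)$, $(a_i,0)$ and $(0,a'_i)$, $i\ge1$, form a pointed family of the required size. In a nonzero solution of~\eqref{eq:tverberg} the first vector has positive coefficient. Thus a Tverberg coloring consists of Tverberg colorings of the two families that agree at the index $0$. There are at most $r!^2\Tv_r(d)\Tv_r(d')/r$ of these.
\end{proof}

\subsubsection*{Tensors}

Let $F=\Z^r$ have basis $f_1,\ldots,f_r$, and put $\one=\sum_jf_j$. Let $W=F/\Z\one\subset V$, and let $A\subset F$ be the sum-zero sublattice, which is dual to $W$. A \emph{monomial} in $W^{\otimes n}$ is a tensor $\pm w_{j_1}\otimes\cdots\otimes w_{j_n}$. The \emph{length} $\|T\|$ of $T\in W^{\otimes n}$ is the least number of monomials with sum $T$. Length is subadditive, submultiplicative, and invariant under $S_r$ and under permutations of the factors. Put
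\[
 D=\sum_{g\in S_m}\sgn(g)\,w_{g(1)}\otimes\cdots\otimes w_{g(m)} .
\]
Any $m$ of the $w_j$ form a basis of $W$, and $D$ is, up to sign, the antisymmetrization of each of these bases. We have $gD=\sgn(g)D$ for $g\in S_r$.

\subsubsection*{Cohomology}

We refer to Brown~\cite[Chapters~III and~VI]{Brown} for Tate cohomology $\hH^*$, cup products, and the transfer $\tr$. For a finite group $\Gamma$ put $N_\Gamma=\sum_{g\in\Gamma}g$, and call the elements of $N_\Gamma M$ the \emph{$\Gamma$-norms} in a module $M$. Then $\hH^0(\Gamma,M)=M^\Gamma/N_\Gamma M$, and the transfer in degree zero is the sum over coset representatives. Classes in $\hH^{-1}(\Gamma,M)$ are represented by elements killed by $N_\Gamma$. The connecting map from degree $-1$ to degree $0$ lifts such an element and applies $N_\Gamma$.

For $\Gamma\le S_r$, let $\partial$ be the connecting map of
\begin{equation}\label{eq:sequence}
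 0\longrightarrow W^{\otimes(n-1)}\longrightarrow F\otimes W^{\otimes(n-1)}\longrightarrow W^{\otimes n}\longrightarrow0,
\end{equation}
and let $\gamma=\partial^n:\hH^i(\Gamma,W^{\otimes n})\to\hH^{i+n}(\Gamma,\Z)$. The map $\gamma$ commutes with restriction and transfer, and $\gamma(u\cup u')=\pm\gamma(u)\gamma(u')$. It is bijective when $\Gamma$ acts freely on the colors, since $F$ is then a free module. Put
\[
 e=\gamma(D\otimes D)\in H^{2m}(S_r,\Z).
\]

\begin{lemma}\label{lem:gamma}\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item Up to sign, $e$ is the Euler class of $V\oplus V$. Over a group of even permutations, $\gamma(D)$ is, up to sign, the Euler class of $V$. Both classes vanish on intransitive subgroups.
\item If $u\in\hH^i(S_r,W^{\otimes n})$ and $\gamma(u)=0$, then $u\cup D^{\otimes2n}=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Wedging with $\one$ gives exact sequences $0\to\Lambda^{n-1}W\to\Lambda^nF\to\Lambda^nW\to0$, and antisymmetrization maps them to~\eqref{eq:sequence}. For $1\le n\le m$ they splice to the augmented cochain complex of the boundary of the $m$-simplex, which is the unit sphere of $V$. The resulting element of $\operatorname{Ext}^m(\Lambda^mW,\Z)$ is the twisted Euler class of $V$, and a generator of $\Lambda^mW$ is sent to $D$. An intransitive subgroup fixes a nonzero vector of $V$, so the Euler classes vanish on it.

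(b) We use induction on $n$, the case $n=0$ being trivial. By induction, $\partial(u\cup D^{\otimes(2n-2)})=\partial u\cup D^{\otimes(2n-2)}=0$. Hence $u\cup D^{\otimes(2n-2)}$ comes from a group $\hH^i(S_r,F\otimes M)\cong\hH^i(S_m,M)$. The cup product with $D\otimes D$ vanishes on this group, because $D\otimes D$ is the $S_m$-norm of $w_1\otimes\cdots\otimes w_m\otimes D$.
\end{proof}

\section{Short tensors}\label{sec:short}

This section proves the following algebraic form of Theorem~\ref{thm:map}.

\begin{theorem}\label{thm:tensor}
For $r$ as in Theorem~\ref{thm:main}, there are an even $k\ge2$ and $T\in W^{\otimes km}$ such that $T-D^{\otimes k}$ is an $S_r$-norm and $\|T\|<m!^k$.
\end{theorem}

Until the final proof of the section, let $r=p^a$ with $p\in\{2,3\}$ and $a\ge2$. Identify the colors with the elements of $E=\F_p^a$, and regard $E$ as the group of translations in $S_r$. Translations are even permutations, so $D$ is $E$-invariant.

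Let $\tau:A\to W^{\otimes(m-1)}$ be contraction with the first factor of $D$. It is $E$-equivariant. Put $\tau_s=\tau(f_s-f_0)$ for $s\in E$. Expanding $D$ in the basis $\{w_s:s\ne s'\}$ shows that
\begin{equation}\label{eq:tau}
 \tau_0=0,\qquad D=\sum_{s\in E}w_s\otimes\tau_s,\qquad \|\tau_s-\tau_{s'}\|\le(m-1)!\,.
\end{equation}

Each character $\chi$ of $E$ has a class $x_\chi\in H^2(E,\Z)$. Since $V\otimes\mathbb C$ is the sum of the $m$ nontrivial characters, Lemma~\ref{lem:gamma}(a) gives
\begin{equation}\label{eq:product}
 e|_E=\pm\prod_{\chi\ne1}x_\chi .
\end{equation}
In positive degrees $H^*(E,\Z)$ embeds in $H^*(E,\F_p)$. The latter is a free module over the polynomial ring $P$ in $a$ variables generated by the $x_\chi$. In particular, multiplication by $e$ is injective in positive degrees.

\subsection{An invariant expansion}

Let $H<E$ be a subgroup of index $p$, and put $h=|H|=r/p$.

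\begin{lemma}\label{lem:cycle}
For every $k\ge1$ there is $B\in W^{\otimes km}$ with $N_HB=D^{\otimes k}$ and $\|B\|\le(1+o(1))\,m!^k/h$, as $k\to\infty$.
\end{lemma}
\begin{proof}
Let $\pi:E\to H$ be a linear projection. With indices taken modulo $k$, put
\[
 C_k=\sum_{s_1,\ldots,s_k\in E}\ \bigotimes_{l=1}^k\Bigl(w_{s_l}\otimes\bigl(\tau_{s_l}-\tau_{\pi(s_{l-1})}\bigr)\Bigr).
\]
Translation by $g\in H$ sends the term of $(s_l)$ to the term of $(s_l+g)$. A term vanishes if $s_l=\pi(s_{l-1})$ for some $l$. Any $i<k$ of these $k$ equations have $r^{k-i}$ common solutions, and all $k$ have $h$. By inclusion--exclusion, $m^k+(-1)^k(h-1)$ sequences satisfy none of them. Taking one such sequence from each $H$-orbit and using~\eqref{eq:tau}, we write $C_k$ as the $H$-norm of a tensor of length at most $(m^k+h)(m-1)!^k/h$.

Now expand the product. If the $l$th factor contributes $-\tau_{\pi(s_{l-1})}$ and the next contributes $\tau_{s_{l+1}}$, then $s_l$ occurs only in $w_{s_l}$, and the sum over $s_l$ is zero. So all factors must make the same choice, and
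\begin{equation}\label{eq:cycle}
 C_k=D^{\otimes k}+(-1)^k\,\Xi_k ,
\end{equation}
where $\Xi_k$ is obtained by permuting the tensor factors of $\Xi^{\otimes k}$, and
\[
 \Xi=\sum_{s\in E}w_s\otimes\tau_{\pi(s)} .
\]
The $p$ terms with $\pi(s)=0$ vanish, so $\|\Xi\|\le(r-p)(m-1)!<m!$.

The group $H$ is intransitive and acts freely, so $D$ is an $H$-norm by Lemma~\ref{lem:gamma}(a). By~\eqref{eq:cycle} with $k=1$, we have $\Xi=N_HR$ for some $R$. Therefore $\Xi^{\otimes k}=N_H(R\otimes\Xi^{\otimes(k-1)})$ is the $H$-norm of a tensor of length $o(m!^k)$. The lemma follows from~\eqref{eq:cycle}.
\end{proof}

\subsection{Dividing by a character}

\begin{lemma}\label{lem:divide}
Let $\chi$ be a nontrivial character of $E$. For every $k\ge1$ there is an $E$-invariant tensor $Z_\chi\in W^{\otimes((2k+1)m-2)}$ such that
\[
 x_\chi\,\gamma(Z_\chi)=\pm\gamma(D)^{2k+1}\qquad\text{and}\qquad \|Z_\chi\|\le(1+o(1))\,\frac{2h-1}{h^2m}\,m!^{2k+1}.
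\]
\end{lemma}
\begin{proof}
Let $H=\ker\chi$ and $Q=E/H$. Let $\iota\in H^1(Q,I)$ and $\alpha\in H^1(E,A)$ be the classes of the augmentation sequences
\[
 0\to I\to\Z[Q]\to\Z\to0\qquad\text{and}\qquad0\to A\to F\to\Z\to0 .
\]
The middle terms are free over $Q$ and $E$, respectively. Hence the cup products with $\iota$ and $\alpha$, which are the corresponding connecting maps, are isomorphisms in the Tate cohomology of these groups.

Let $c_0=H$, let $c_1$ be another coset, and put $y=N_Q(c_0\otimes(c_1-c_0))\in I\otimes I$. The element $c_1-c_0$ generates $\hH^{-1}(Q,I)=I/I^2\cong\Z/p$. So $y=\pm\iota\cup(c_1-c_0)$ generates $\hH^0(Q,I\otimes I)$. By periodicity, $x_\chi\cup y$ generates $H^2(Q,I\otimes I)\cong\Z/p$, and so does $\iota\cup\iota$. As $p\le3$,
\begin{equation}\label{eq:iota}
 x_\chi\cup y=\pm\iota\cup\iota .
\end{equation}
We inflate this identity to $E$.

Let $B$ be given by Lemma~\ref{lem:cycle}, and put $U=W^{\otimes km}$. Define an $E$-equivariant map
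\[
 \phi:\Z[Q]\to F\otimes U,\qquad \phi(c)=\sum_{s\in c}f_s\otimes sB .
\]
The augmentation of $F$ sends $\phi(c)$ to $\sum_{s\in c}sB=D^{\otimes k}$, for every coset $c$. Thus $\phi(I)\subseteq A\otimes U$ and $\phi_*\iota=\alpha\cup D^{\otimes k}$. Put
\[
 \eta=B\otimes\phi(c_1-c_0)\in U\otimes A\otimes U .
\]
Then $(\phi\otimes\phi)(y)=N_E(f_0\otimes\eta)$. The left side lies in $A\otimes U\otimes A\otimes U$. So $N_E\eta=0$, and the class of $(\phi\otimes\phi)(y)$ is $\pm\alpha\cup\eta$. Applying $\phi\otimes\phi$ to~\eqref{eq:iota} and cancelling $\alpha$ gives
\[
 x_\chi\cup\eta=\pm D^{\otimes k}\cup\alpha\cup D^{\otimes k}.
\]

We have $\tau_*\alpha=\pm\partial D$. Indeed, $\alpha$ is represented by the cocycle $g\mapsto f_g-f_0$, and the lift $\widetilde D=\sum_sf_s\otimes\tau_s$ of $D$ satisfies $g\widetilde D-\widetilde D=-\one\otimes\tau_g$. Let $\eta'$ be obtained from $\eta$ by applying $\tau$ to the middle factor. It follows that $N_E\eta'=0$ and $x_\chi\gamma(\eta')=\pm\gamma(D)^{2k+1}$. Explicitly,
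\[
 \eta'=\sum_{s\in c_1}B\otimes\tau_s\otimes sB-\sum_{s\in c_0}B\otimes\tau_s\otimes sB .
\]
Since $\tau_0=0$, we have $\|\eta'\|\le(2h-1)(m-1)!\,\|B\|^2$.

It remains to compute $\partial\eta'$. Write $\eta'=\sum_iw_{s_i}\otimes\mu_i$ as a shortest sum of monomials. Then $N_E\sum_if_{s_i}\otimes\mu_i=\one\otimes Z_\chi$ for an invariant tensor $Z_\chi$ representing $\partial\eta'$. The coefficient of $f_0$ shows that $Z_\chi$ is the sum of the translates of the $\mu_i$ by $-s_i$. Thus $\|Z_\chi\|\le\|\eta'\|$ and $\gamma(Z_\chi)=\gamma(\eta')$.
\end{proof}

\begin{lemma}\label{lem:E}
There are $K\ge1$ and $Z\in W^{\otimes Km}$ such that $Z-D^{\otimes K}$ is an $E$-norm and $\|Z\|<m!^K$.
\end{lemma}
\begin{proof}
Let $Z=\bigotimes_{\chi\ne1}Z_\chi$ and $K=m(2k+1)-2$. By~\eqref{eq:product} and Lemma~\ref{lem:divide}, $e\,\gamma(Z)=\pm e\,\gamma(D^{\otimes K})$. Both $\gamma$ and multiplication by $e$ are injective. So, after changing the sign of $Z$ if necessary, $Z-D^{\otimes K}$ is an $E$-norm. Moreover,
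\[
 \|Z\|\le(1+o(1))\Bigl(\frac{2h-1}{h^2m}\Bigr)^m m!^{2}\cdot m!^{K}.
\]
Taking $k$ large, it suffices to check that
\begin{equation}\label{eq:saving}
 \frac{h^2m}{2h-1}>m!^{2/m}.
\end{equation}
For $p=2$ the left side is $((m+1)/2)^2$, and~\eqref{eq:saving} is the strict AM--GM inequality for $1,\ldots,m$. For $r=9$ it follows from $14.4^4>42000>8!$. For $r=3^a\ge27$ the left side exceeds $r^2/6$. In that case $m!\le r^{m+1/2}\exp(-m)$, and so $m!^{2/m}\le27^{1/26}\exp(-2)\,r^2<r^2/6$.
\end{proof}

\subsection{Passing to the symmetric group}

We use Quillen's theorem~\cite{Quillen}: for a finite group $\Gamma$, a class in $H^*(\Gamma,\F_p)$ that vanishes on every elementary abelian $p$-subgroup is nilpotent. The next lemma is close to Benson's description of the image of the transfer~\cite{Benson}, and we prove it directly.

By Lemma~\ref{lem:gamma}(a), $e$ vanishes on $S_i\times S_{r-i}$ for $0<i<r$. Transferring back, as in \"Ozaydin's argument~\cite{Ozaydin}, gives
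\begin{equation}\label{eq:binomial}
 \binom ri\,e=0\qquad(0<i<r).
\end{equation}
The greatest common divisor of these binomial coefficients is $p$ if $r$ is a power of a prime $p$, and is $1$ otherwise.

\begin{lemma}\label{lem:transfer}
There are an even $j\ge2$ and an $E$-invariant $Y\in W^{\otimes jm}$ such that $\tr_E^{S_r}Y-D^{\otimes j}$ is an $S_r$-norm.
\end{lemma}
\begin{proof}
The normalizer of $E$ in $S_r$, taken modulo $E$, is $\Gamma=GL_a(\F_p)$. It acts on the polynomial ring $P$, and $N_\Gamma P$ is an ideal of $P^\Gamma$. Every maximal ideal of $P^\Gamma$ comes from a point of $\overline{\F}_p^{\,a}$. If $e$ does not vanish at this point, then by~\eqref{eq:product} the $x_\chi$ take distinct values there, so its $\Gamma$-orbit is free. By interpolation, some element of $N_\Gamma P$ does not vanish at the point. The Nullstellensatz now gives $i\ge1$ and a homogeneous $z\in P$ with $N_\Gamma z=e^i|_E$. We regard $z$ as an integral class.

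Put $u=e^{i+1}-\tr_E^{S_r}(ez)$. This is a multiple of $e$, so $pu=0$ by~\eqref{eq:binomial}, and $u$ vanishes on intransitive subgroups. It also vanishes on $E$. Indeed, in the double coset formula the terms outside the normalizer factor through proper subgroups of $E$, where $e=0$, and the other terms add up to $N_\Gamma(ez)=e^{i+1}$.

Every transitive elementary abelian subgroup of $S_r$ is conjugate to $E$. By Quillen's theorem some power $u^l$ is divisible by $p$, and so $u^{l+1}=0$. The image of $\tr_E^{S_r}$ is an ideal, and it therefore contains a power of $e$.

As $\gamma$ is bijective over $E$, we obtain an even $j'$ and an $E$-invariant $Y'$ with $\gamma(\tr_E^{S_r}Y'-D^{\otimes j'})=0$. By Lemma~\ref{lem:gamma}(b) we may take $Y=Y'\otimes D^{\otimes2j'm}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tensor}]
If $r$ is not a prime power, then $e=0$ by~\eqref{eq:binomial}. By Lemma~\ref{lem:gamma}(b), some even power of $D$ is an $S_r$-norm, and we take $T=0$.

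Otherwise let $Z$ and $Y$ be given by Lemmas~\ref{lem:E} and~\ref{lem:transfer}. For even $l$, put $k=j+lK$ and $T=\tr_E^{S_r}(Y\otimes Z^{\otimes l})$. Modulo $S_r$-norms,
\[
 T\equiv\tr_E^{S_r}(Y\otimes D^{\otimes lK})=(\tr_E^{S_r}Y)\otimes D^{\otimes lK}\equiv D^{\otimes k}.
\]
Finally, $\|T\|\le r!\,\|Y\|\,\|Z\|^l<m!^k$ for large $l$.
\end{proof}

\section{From tensors to equivariant maps}\label{sec:maps}

We realize the tensor by the usual cochain-level obstruction theory; compare the finger moves of Mabillard and Wagner~\cite{MW}.

\begin{proof}[Proof of Theorem~\ref{thm:map}]
Let $T=D^{\otimes k}+N_{S_r}R$ be given by Theorem~\ref{thm:tensor}. Let $J$ be the join of $n=(k+1)m+1$ copies of the set of colors. We view its points as nonnegative $n\times r$ matrices of total sum one, with at most one nonzero entry in each row. Then $\dim J=\dim V^{k+1}$.

Facets of $J$ are colorings of the rows. Orienting them by the order of the rows identifies the top-dimensional cochains with $F^{\otimes n}$. The coboundary of a ridge omitting row $i$ is, up to sign, the corresponding basis tensor with $\one$ in position $i$. Call a face \emph{free} if it uses at least $m$ colors. These are the faces with trivial stabilizer. Put $N'=\sum_{g\in S_r}\sgn(g)g$.

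An equivariant map $J\to V^{k+1}$ with no zeros on the ridges has a \emph{degree cochain}. Its value on a facet is the degree of the map from the boundary of that facet to $V^{k+1}\setminus\{0\}$. As $k$ is even, $S_r$ acts on the orientation of $V^{k+1}$, and hence on this cochain, by the sign character. Given a free ridge, we may take a connected sum with a map of degree $\pm1$ in its interior, and do the same equivariantly on its translates. This adds $\pm N'$ of the coboundary of the ridge to the degree cochain.

Let $I_0=\{1,\ldots,m\}$, and split the rows after row $r$ into consecutive blocks $I_1,\ldots,I_k$ of size $m$. We start with the linear map
\[
 \Bigl(\xi_r+\sum_{i\in I_l}\xi_i\Bigr)_{0\le l\le k}.
\]
Its zeros are the barycenters of the facets in which every set $I_l\cup\{r\}$ receives all colors, and the map is injective on these facets. Exchanging the colors of two rows in one block reverses the sign of the degree. So, for a suitable orientation, the degree cochain is $N'(\omega\otimes\Delta^{\otimes k})$, where $\omega=f_1\otimes\cdots\otimes f_r$ and $\Delta$ is the antisymmetrization of $f_1\otimes\cdots\otimes f_m$.

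Let $\widetilde T,\widetilde R\in F^{\otimes km}$ be lifts of $T$ and $R$, where $\widetilde T$ has $\ell^1$-norm $\|T\|$. The tensor $\widetilde T-\Delta^{\otimes k}-N_{S_r}\widetilde R$ vanishes in $W^{\otimes km}$, so its product with $\omega$ is an integer combination of coboundaries of free ridges. Moreover,
\[
 N'(\omega\otimes N_{S_r}\widetilde R)=N'\bigl((N'\omega)\otimes\widetilde R\bigr)\qquad\text{and}\qquad N'\omega=N'(f_1\otimes\cdots\otimes f_m\otimes\one).
\]
The second identity shows that $(N'\omega)\otimes\widetilde R$ is such a combination too. Hence finitely many PL modifications on free ridges turn the degree cochain into $N'(\omega\otimes\widetilde T)$.

On the facets that are not free we keep the linear map, which has no zeros there. By Hopf's theorem, on a free facet with boundary degree $\delta$ there is a PL extension with exactly $|\delta|$ zeros, near each of which it is affine and injective. We may place these zeros at arbitrary interior points, and we place them where the $r$ column sums are distinct. Choosing the extensions equivariantly gives a map $G_0:J\to V^{k+1}$ with at most $r!\,\|T\|$ zeros. Extend $G_0$ to the cone over $J$ by positive homogeneity.

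Let $d=k+1$. A matrix in $X_d$ has $n+m$ rows, and its first $n$ rows form a nonzero point of this cone. Let $G:X_d\to V^d$ apply $G_0$ to these rows. At a zero of $G$, the heaviest column of the first $n$ rows has sum one, and the last $m$ rows fill the other $m$ columns, one each. So every zero of $G_0$ gives exactly $m!$ zeros of $G$, and they are simple. Their total number is at most $r!\,m!\,\|T\|<r!\,m!^d$.
\end{proof}

\section{From equivariant maps to point sets}\label{sec:affine}

In this section we prove Theorem~\ref{thm:affine}, for arbitrary $r\ge3$. Write $X=X_d$ and $n=(d+1)m+1$. The coordinates $u_j$ of $u\in V$ are defined up to a common additive constant, so their order is well defined. We say that $u$ is \emph{strict} if they are distinct. Write $t_+=\max\{t,0\}$.

\subsection{The gadget}

The \emph{gadget} is the following family of $3m$ vectors $b_i\in\R^3$. It has one copy of each of
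\[
 (1,1,2),\qquad v=(0,2,1),\qquad v'=(0,1,1),
\]
and $m-1$ copies of each of $(1,-2,-1)$, $(0,1,0)$ and $(0,0,1)$. The functional $(4,1,1)$ is positive on all of them. A \emph{solution} for the \emph{input} $u\in V$ is a coloring of the gadget together with coefficients $\lambda_i\ge0$ such that
\[
 (1,0,0)\otimes u+\sum_i\lambda_i\,b_i\otimes w_{j(i)}=0 .
\]
Its \emph{output} is $\lambda w_a$, where $\lambda$ and $a$ are the coefficient and the color of $v$. Put
\[
 \Phi(u)=\sum_{a<b}|u_a-u_b|\,(w_a+w_b),\qquad
 \Psi(u)=\frac1{2m^3}\Bigl(\Phi(u)-(2m^2-3m+3)\,u\Bigr).
\]

\begin{lemma}\label{lem:gadget}\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item All coefficients of all solutions are $O(|u|)$.
\item For strict $u$ there are exactly $m!^3$ solutions, and they have distinct colorings. These colorings depend only on the order of the coordinates of $u$. Given this order and the coloring, the output is linear in $u$.
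\item For strict $u$ the average output is $\Psi(u)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We treat the last two coordinates as a plane, in which $v=(2,1)$ and $v'=(1,1)$. Let $\lambda,\lambda'$ be the coefficients of $v,v'$, and let $a,b$ be their colors. The \emph{height} of a color is its weighted sum in this plane, leaving out the copies of $(0,1,0)$ and $(0,0,1)$. There are only $r-2$ copies of each of these two vectors. So the heights can be equalized only if, in each coordinate, the maximum height is attained at least twice. If both maxima are attained exactly twice, this can be done in exactly $(m-1)!^2$ ways.

(a) By homogeneity and compactness, it suffices to show that all coefficients vanish when $u=0$. Only $m$ vectors have a nonzero first coordinate, so their coefficients vanish. If $(\lambda,\lambda')\ne(0,0)$, then both maxima are positive, which forces $a\ne b$ and $\lambda v=\lambda'v'$. This is impossible. So all heights are zero, and the remaining coefficients vanish too.

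(b) Put $g_j=\max_iu_i-u_j$. The first coordinate forces the $m$ vectors $(1,*,*)$ to receive the $m$ colors $j$ with $g_j>0$, one each, with coefficients $g_j$. There are $m!$ ways to do this. Let $s$ be the color of $(1,1,2)$, and subtract $g_s(1,2)$ from all heights. Before $v$ and $v'$ are added, color $s$ has height $0$, and each color $j\ne s$ has height $-y_j$, where
\[
 y_j=(g_s+2g_j,\ 2g_s+g_j)=3g_s\,v'-\delta_j\,v,\qquad \delta_j=g_s-g_j\ne0 .
\]
Both coordinates of $y_j$ are positive. Hence only the colors $s$, $a$ and $b$ can attain a maximum.

Suppose that $s,a,b$ are distinct. The heights of $a$ and $b$ have the form
\[
 (2z+3g_s,\ z)\qquad\text{and}\qquad(z'+\delta_b,\ z').
\]
If $a$ attained the second maximum, then $z\ge\max\{z',0\}$. As $\delta_b\le g_s$, it would then be the only color attaining the first maximum. Therefore $z'=0$ and $2z+3g_s=(\delta_b)_+$. This gives exactly one pair of positive coefficients, with
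\[
 \lambda=\tfrac12\bigl(g_s+2g_a+(\delta_b)_+\bigr),
\]
and each maximum is attained exactly twice.

Otherwise $\{s,a,b\}=\{s,j\}$ for some $j\ne s$, and these two colors have equal heights. The formula for $y_j$ gives $b=j$, $\lambda'=3g_s$ and $\lambda=|\delta_j|$, with $a=s$ if $\delta_j>0$ and $a=j$ if $\delta_j<0$. Again each maximum is attained exactly twice.

In total there are $m(m-1)+m=m^2$ pairs $(a,b)$, and $m!\cdot m^2\cdot(m-1)!^2=m!^3$ solutions. The other assertions follow from the formulas.

(c) Fix $s$. Using $\sum_{a\ne s,b}w_a=-w_s-w_b$, the outputs for the $m^2$ pairs add up to
\begin{align*}
 &\frac{m-1}2\sum_{j\ne s}(g_s+2g_j)w_j-\frac12\sum_{j\ne s}(\delta_j)_+(w_s+w_j)+\sum_{j\ne s}\Bigl((\delta_j)_+(w_s+w_j)-\delta_jw_j\Bigr)\\
 &\qquad=-mu-\frac{3(m-1)}2\,g_sw_s+\frac12\sum_{j}(u_j-u_s)_+(w_s+w_j).
\end{align*}
Here we used $\sum_jg_jw_j=-u$. Summing over the $m$ equally likely values of $s$ gives $m^3\Psi(u)$.
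\end{proof}

\subsection{Circuits}

A \emph{circuit} is a sequence of maps $h_1,\ldots,h_L:X\to V$ with
\begin{equation}\label{eq:circuit}
 h_\nu=\Psi(u_\nu),\qquad u_\nu=\sum_i\beta_{\nu i}\,\xi_i+\sum_{\nu'<\nu}c_{\nu\nu'}h_{\nu'},
\end{equation}
for real constants $\beta_{\nu i}$ and $c_{\nu\nu'}$. We call the $u_\nu$ the \emph{gate inputs}. A map $X\to V$ is \emph{computable} if it is a linear combination of the $\xi_i$ and the $h_\nu$ of some circuit.

\begin{lemma}\label{lem:universal}
Every $S_r$-equivariant PL map $X\to V$ is computable.
\end{lemma}
\begin{proof}
Computable maps form a vector space closed under composition with $\Phi$. Sort the coordinates of $u\in V$ increasingly. The map $\frac12(\Phi(u)+ru)$ preserves their order and multiplies the $i$th gap between consecutive coordinates by $i$. So a linear combination of its iterates keeps only the last gap. That is, we may compose with $\tp(u)=gw_j$, where $u_j$ is the largest coordinate and $g$ is its lead over the second largest.

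For a function $\varphi:X\to\R$ and a color $a$, put $\Sigma_a\varphi(x)=\sum_{\sigma\in S_r}\varphi(\sigma^{-1}x)\,w_{\sigma(a)}$. If $G=\sum_aG_aw_a$ is equivariant, then $r!\,G=\sum_a\Sigma_aG_a$. It therefore suffices to show that $\Sigma_a\psi$ is computable for every PL function $\psi\ge0$.

Fix distinct rows $i_1,\ldots,i_m$, and put $\rho(x)=\min_{b\le m}x_{i_bb}$. The translates of the set $\{\rho>0\}$ under $S_r$ are pairwise disjoint. Let $\cL$ be the space of functions $\varphi$ vanishing outside this set for which all $\Sigma_a\varphi$ are computable. For $\varepsilon>0$ and every $\varphi$ vanishing outside $\{\rho>0\}$, we have
\begin{align*}
 \Sigma_r\rho&=\tp(-\xi_{i_1}-\cdots-\xi_{i_m}),\\
 \Sigma_b\rho&=\xi_{i_b}-\tp(\xi_{i_b}+\Sigma_r\rho)&&(b\le m),\\
 \Sigma_a(\varphi_+)&=\tp(\Sigma_a\varphi),\\
 \Sigma_j\bigl((\rho-\varepsilon x_{ij})_+\bigr)&=\tp(\Sigma_j\rho-\varepsilon\xi_i),\\
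 \Sigma_a(\rho-\varphi)&=\tp(\Sigma_a\rho+\Sigma_j\varphi)&&(a\ne j,\ 0\le\varphi\le\rho).
\end{align*}
By equivariance, these need only be checked on $\{\rho>0\}$ and outside all its translates. There they follow from the definition of $\tp$ and $r\ge3$. Thus $\cL$ is closed under maxima and minima, and it contains $\rho$ and the functions $x'_{ij}=\min\{\rho/\varepsilon,x_{ij}\}$. It then also contains
\[
 \kappa=(\rho-\varepsilon)_+=\Bigl(\rho-\varepsilon\sum_ix'_{i1}\Bigr)_+ .
\]

Suppose that $0\le\psi\le C\kappa$ for a constant $C$. A PL function is a maximum of minima of finitely many affine functions~\cite{Ovchinnikov}, and on $X$ these can be taken linear, as $\sum_ix_{i1}=1$. Substituting $x'$ for $x$ in such an expression gives $\psi'\in\cL$ that agrees with $\psi$ wherever $\rho\ge\varepsilon$. Hence $\psi=\min\{\psi'_+,C\kappa\}\in\cL$.

Finally, take $\varepsilon=1/(2n)$. At every point of $X$, some choice of rows has $\rho\ge1/n$. So every PL function $\psi\ge0$ is at most a constant times the sum of the functions $\kappa$ over all choices. By taking successive minima, we write $\psi$ as a sum of PL functions of the kind just treated.
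\end{proof}

A circuit computes $G:X\to V^d$ if
\begin{equation}\label{eq:G}
 G=\sum_ip_i\otimes\xi_i+\sum_\nu q_\nu\otimes h_\nu\qquad\text{for some }p_i,q_\nu\in\R^d .
\end{equation}
A point $x\in X$ is \emph{regular} for the circuit if no row of $x$ vanishes and all gate inputs are strict at $x$. Its \emph{type} consists of the support of $x$ and the orders of the coordinates of all gate inputs.

\begin{lemma}\label{lem:generic}
Under the hypothesis of Theorem~\ref{thm:affine}, some circuit computes a map $X\to V^d$ whose zeros are all regular and have at most $t$ different types.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:universal}, some circuit computes $G$. Outside a polyhedron $\Theta\subset X$ of dimension less than $dm$, the weak orders of all gate inputs are locally constant. Perturb the $p_i$ slightly. The map still has exactly $t$ zeros, all simple. For each $x\in X$ the linear map $(p_i)\mapsto\sum_ip_i\otimes\xi_i(x)$ is onto $V^d$, so by a dimension count we may assume that no zero lies in $\Theta$.

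Now add $\varepsilon\sum_i\beta'_{\nu i}\xi_i$ to the formula for $u_\nu$, choosing the vectors $\beta'_\nu$ in turn. We claim that they can be chosen so that the following holds on a fixed neighborhood of each zero, for all small $\varepsilon>0$. The new gate input is $u_\nu+\varepsilon u'_\nu$, where $u'_\nu$ is linear and independent of $\varepsilon$, and it is strict with a constant order.

Suppose that this holds for the earlier gates. As $\Psi$ is linear on the closed cone of vectors with a given order, $u'_\nu$ is the sum of $\sum_i\beta'_{\nu i}\xi_i$ and a linear map that has already been determined. For generic $\beta'_\nu$ it is strict at each of the $t$ zeros. After shrinking the neighborhoods, the order of $u_\nu+\varepsilon u'_\nu$ is the weak order of $u_\nu$ with ties broken by $u'_\nu$. This proves the claim.

For small $\varepsilon$, all zeros of the new map lie in these $t$ neighborhoods, and the type is constant on each.
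\end{proof}

\subsection{Proof of Theorem~\ref{thm:affine}}

Fix a circuit as in Lemma~\ref{lem:generic}, with the notation of~\eqref{eq:circuit} and~\eqref{eq:G}. Let $M$ be large. Implied constants below do not depend on $M$. For each $\nu$ choose $\beta_{\nu1},\ldots,\beta_{\nu M}\in\R^n$ within distance $1/M$ of the coefficient vector $\beta_\nu$, such that no affine hyperplane contains more than $n$ of them. We write $\beta_{\nu\mu i}$ for their coordinates.

\subsubsection*{The construction}

We work in $\R\times\R^d\times(\R^3)^{LM}$, with the blocks $\R^3$ indexed by pairs $(\nu,\mu)$. Coordinates not specified below are zero.
\begin{itemize}
\item For $1\le i\le n$, the $i$th \emph{base vector} has $1$ in $\R$, has $p_i$ in $\R^d$, and has $(\beta_{\nu\mu i},0,0)$ in block $(\nu,\mu)$.
\item Each block $(\nu,\mu)$ contains a copy of the gadget. The vector $v$ of this copy also has $q_\nu/M$ in $\R^d$, and $(c_{\nu'\nu}/M,0,0)$ in every block $(\nu',\mu')$ with $\nu'>\nu$.
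\end{itemize}
With $d'=d+3LM$, these are $(d'+1)m+1$ vectors in $\R^{d'+1}$. The family is pointed. To see this, use the functional $(4,1,1)$ on each block, with weights decreasing rapidly in $\nu$, and add a large multiple of the first coordinate. It suffices to show that there are at most $(t+o(1))\,m!^{3LM}$ Tverberg colorings, as $M\to\infty$.

For each Tverberg coloring fix a nonzero solution of~\eqref{eq:tverberg}. Each block gives a solution of its gadget. If the coefficients of the base vectors were all zero, then by Lemma~\ref{lem:gadget}(a) and induction on $\nu$ all coefficients would be zero. So, by the equation in the first coordinate, we can normalize the solution so that the base coefficients form a matrix $x\in X$.

Let $h_\nu$ now denote the average output of the $M$ gadgets $(\nu,\mu)$, and call $z=(x,h_1,\ldots,h_L)$ the \emph{state} of the coloring. We regard $u_\nu$ and $G$ as linear functions of $z$. Define $u_{\nu\mu}(z)$ like $u_\nu(z)$, with $\beta_{\nu\mu}$ in place of $\beta_\nu$. Then gadget $(\nu,\mu)$ has input $u_{\nu\mu}(z)$, and the equation in $\R^d$ says that $G(z)=0$. By Lemma~\ref{lem:gadget}(a), all states lie in a compact set independent of $M$.

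The states satisfying $G(z)=0$ and $h_\nu=\Psi(u_\nu(z))$ for all $\nu$ correspond to zeros of the circuit. By compactness there is $\delta>0$ with the following property. If $G(z)=0$ and
\begin{equation}\label{eq:typical}
 |h_\nu-\Psi(u_\nu(z))|\le\delta\qquad\text{for all }\nu,
\end{equation}
then $z$ has one of the $t$ types of these zeros, and the coordinates of each $u_\nu(z)$ are at least $\delta$ apart. Call a Tverberg coloring \emph{typical} if its state satisfies~\eqref{eq:typical}.

\subsubsection*{Typical colorings}

The type determines the colors of the base vectors. For large $M$, it also determines the order of every input $u_{\nu\mu}(z)$, and these inputs are strict. By Lemma~\ref{lem:gadget}(b), there are at most $t\,m!^{3LM}$ typical colorings.

\subsubsection*{Other colorings}

Partition the states into sets of diameter at most $1/M$, and refine this partition by the weak orders of all $u_{\nu\mu}(z)$. These orders are determined by the signs of $O(M)$ linear functions on a space of fixed dimension. So we obtain $M^{O(1)}$ classes. Fix a class and a state $z^*$ in it.

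Distinct columns of a matrix in $X$ are different vectors. Hence a tie between two given coordinates of $u_{\nu\mu}(z^*)$ confines $\beta_{\nu\mu}$ to an affine hyperplane that does not depend on $\mu$. It follows that only $O(1)$ inputs are not strict. These gadgets and the base vectors have $O(1)$ colorings in total.

For each of the other gadgets choose one of its $m!^3$ solutions for the input $u_{\nu\mu}(z^*)$, uniformly and independently, and let $o_{\nu\mu}$ be its output. By Lemma~\ref{lem:gadget}, these random vectors are bounded and have mean $\Psi(u_\nu(z^*))+O(1/M)$.

A Tverberg coloring whose state $z$ lies in the class agrees with one such choice on these gadgets. By Lemma~\ref{lem:gadget}(a) and~(b), it satisfies
\[
 h_\nu=\frac1M\sum_\mu o_{\nu\mu}+O(1/M).
\]
If it is not typical and $M$ is large, then for some $\nu$ the sum $\sum_\mu o_{\nu\mu}$ differs from its mean by at least $\delta M/2$. By Hoeffding's inequality~\cite{Hoeffding}, this event has probability $\exp(-\Omega(M))$. So the number of Tverberg colorings that are not typical is at most
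\[
 M^{O(1)}\exp(-\Omega(M))\,m!^{3LM}=o\bigl(m!^{3LM}\bigr).
\]
Thus $r!\Tv_r(d')\le(t+o(1))\,m!^{d'-d}$, as required.\qed

\section{Concluding remarks}\label{sec:remarks}

\subsubsection*{The remaining values of $r$.}

The arguments of Sections~\ref{sec:maps} and~\ref{sec:affine} apply to every $r\ge3$. A single tensor as in Theorem~\ref{thm:tensor} would therefore refute Sierksma's conjecture for any further value of $r$. Our construction does not supply one. For $r=p^a$ with $a\ge2$, Lemma~\ref{lem:divide} saves a factor of about $r^2/(2p)$, while~\eqref{eq:saving} asks for about $\exp(-2)\,r^2$. This is the source of the restriction $p\le3$. For prime $r$ the subgroup $H$ is trivial, and Lemma~\ref{lem:cycle} gives nothing.

\begin{question}
Is $\Tv_3(d)=2^d$ for every $d$? Does Sierksma's conjecture hold for every prime $r$?
\end{question}

\subsubsection*{Low dimensions.}

In our examples $d$ is much larger than $r$.

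\begin{question}
For fixed $d$, is $\Tv_r(d)=(r-1)!^d$ for all sufficiently large $r$?
\end{question}

\end{document}
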